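\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\title{Expanders Meet Determinants: Coset Graphs of Nearly Optimal Degree\\ and Explicit Easy Instances of Noisy $k$-XOR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A coset graph is a bipartite graph whose $k$ neighbor functions are linear maps $\F_2^m\to\F_2^d$. B{\l}asiok, Lou, Rosen and Sudan recently used expanding coset graphs to show that expansion does not make noisy $k$-XOR hard. Their graphs are the lossless expanders of Guruswami, Umans and Vadhan (JACM 2009), which expand sets of size $2^t$ by a factor $(1-\eps)k$ at degree about $(mt/\eps)^{1+\delta}$, with $d=O(t/\delta+\log(m/\eps))$.

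We remove the factor $t$. We give explicit coset graphs of degree $O((m/\eps)^{1+\delta})$ with the same bound on $d$, and of degree $O(m/\eps)$ with $d=O(t\log^2(m/\eps))$. More generally, once $d$ exceeds a constant times $t\log(m/\eps)$, our degree is optimal among all coset graphs up to a factor $O(\log^2(m/\eps))$. The proof counts collisions as zeros of a single determinant on a Carlitz torsion curve.

The same method gives lossless expanders that are linear over a field of polynomial size. These yield an explicit family with $N$ variables, $N^{O(1)}$ constraints, polylogarithmic arity and $(N^{1-\alpha},1-o(1))$-expansion, on which noisy $k$-XOR is decidable in polynomial time at any fixed noise rate below $1/2$. No conjecture on Reed-Muller codes is needed.
\end{abstract}

\section{Introduction}

Unbalanced lossless expanders are a basic tool in pseudorandomness, and they are the constraint graphs on which much of local cryptography is built. B{\l}asiok, Lou, Rosen and Sudan~\cite{BLRS26} showed that such an expander can give an \emph{easy} instance of noisy $k$-XOR when its neighbor functions are linear.

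Their argument needs a supply of linear expanders, and the supply is thin. They use the construction of Guruswami, Umans and Vadhan~\cite{GUV09}, and they ask whether random linear maps would also expand. Oliveira, Santhanam and Tell~\cite{OST19} had earlier asked how good an expander with affine neighbor functions can be. In this paper we determine the best possible degree, up to small factors and over a wide range of parameters, by an explicit construction. We then use the same method to improve the easy instances.

\subsection{Coset Graphs and the Noisy $k$-XOR Problem}

Logarithms are in base $2$. A $k$-left-regular bipartite graph is \emph{$(T,1-\eps)$-expanding} if each set $S$ of at most $T$ left vertices has at least $(1-\eps)k|S|$ neighbors.

\begin{definition}[\cite{BLRS26}]
Let $A_1,\dots,A_k:\F_2^m\to\F_2^d$ be linear maps. Their \emph{$(m,k,d)$-coset graph} has the $M=2^m$ vectors $v\in\F_2^m$ on the left and the $N=k2^d$ pairs in $[k]\times\F_2^d$ on the right. The neighbors of $v$ are the pairs $(i,A_iv)$.
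\end{definition}

Such a graph is $(T,1-\eps)$-expanding exactly when
\begin{equation}\label{eq:loss}
\sum_{i=1}^k\bigl(|S|-|A_iS|\bigr)\le\eps k|S|\qquad\text{whenever }|S|\le T .
\end{equation}
We call a family \emph{explicit} if the matrices $A_i$ can be computed deterministically in time $\poly(m,k)$.

\begin{definition}
Let $A_H\in\F_2^{M\times N}$ be the adjacency matrix of a bipartite graph $H$. The \emph{$\eta$-noisy XOR problem} on $H$ asks us to tell a uniform $y\in\F_2^M$ (the null case) from $y=A_Hx+e$ (the planted case). Here $x$ is uniform and the entries of $e$ are independent $\mathsf{Ber}(\eta)$ bits.
\end{definition}

\subsection{Degree and Expansion}

Write $T=2^t$. For each $\alpha>0$, the graphs of~\cite{GUV09} have degree $O((mt/\eps)^{1+1/\alpha})$ and $N\le k^2T^{1+\alpha}$. They are coset graphs when their parameters are powers of two. Kalev and Ta-Shma~\cite{KT22} obtain comparable parameters from multiplicity codes. In both constructions the degree contains the product $mt$, even if $N$ is allowed to be a large power of $T$.

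The probabilistic method does not help for coset graphs. A choice of $k$ linear maps has only $kdm$ random bits, which is far too few for a union bound over the sets $S$. To our knowledge, it was not known whether the factor $t$ can be removed even non-explicitly.

For noisy XOR, \cite{BLRS26} prove two theorems, both with polylogarithmic arity and $(N^{1-\alpha},1-o(1))$-expansion. The first tolerates noise $1/3$ but needs $M=2^{\Theta(\log^2N)}$. The second has $M=N^{O(1)}$, but it tolerates only noise $N^{-c}$ and assumes a conjecture on Reed-Muller codes over the erasure channel.

\subsection{Our Results}

Our first theorem removes the factor $t$ and shows that little more can be removed.

\begin{mainthm}\label{thm:main1}
There is an absolute constant $C$ with the following property. Let $m\ge2$ and $1\le t\le m$ be integers, let $0<\eps<1/2$, and put $L=\log(m/\eps)$.
\begin{enumerate}
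\item[(a)] For every integer $d$ with $CtL\le d\le m$, there is an explicit $(2^t,1-\eps)$-expanding $(m,k,d)$-coset graph with
\[ k\le CL^2\cdot\frac{mt}{\eps d}. \]
\item[(b)] For every $0<\delta<1$, there is an explicit $(2^t,1-\eps)$-expanding $(m,k,d)$-coset graph with
\[ k\le\frac C\delta\Bigl(\frac m\eps\Bigr)^{1+\delta}\qquad\text{and}\qquad d\le C\Bigl(\frac t\delta+L\Bigr). \]
\item[(c)] Every $(2^t,1-\eps)$-expanding $(m,k,d)$-coset graph with $d\le m/2$ has
\[ k\ge\frac14\cdot\frac{mt}{\eps d}. \]
\end{enumerate}
\end{mainthm}

For constant $\eps$, parts (a) and (c) agree up to a factor $O((\log\log M)^2)$. Taking $d=\Theta(tL^2)$ in (a) gives degree $O(\log M)$. Part (b) gives degree $(\log M)^{1+\delta}$ with $N$ polynomial in $T$ and $k$. In the language of condensers~\cite{TUZ07}, these are linear lossless condensers for $m$-bit sources with seed length $\log(m/\eps)+O(1)$ and $(1+\delta)\log(m/\eps)+O_\delta(1)$, respectively.

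Our second theorem obtains the best parameters of both theorems of~\cite{BLRS26} at once, for the distinguishing problem, and it is unconditional.

\begin{mainthm}\label{thm:main2}
For all constants $0<\alpha<1$ and $\eta<1/2$, there is an explicit infinite family of $(N^{1-\alpha},1-o(1))$-expanding coset graphs with
\[ M=N^{O(1)}\qquad\text{and}\qquad k=(\log N)^{O(1/\alpha)} \]
on which the $\eta$-noisy XOR problem is solvable in time $\poly(N)$ with advantage $1-o(1)$. For a suitable constant $\eta=\eta(\alpha)>0$, one can take $N<M\le N^{1+\alpha}$.
\end{mainthm}

These results have limits. We do not decide whether uniformly random coset graphs expand. Main Theorem~\ref{thm:main1} does not improve on~\cite{GUV09} when one insists on $N\approx T^{1+\alpha}$ with small $\alpha$. It is optimal only among coset graphs, since a random non-linear graph saves a further factor of order $t$. The algorithm of Main Theorem~\ref{thm:main2} distinguishes, and we do not claim that it recovers $x$.

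\subsection{Our Techniques}

We place the maps $A_i$ on an algebraic curve and attach to each set $S$ one function on that curve, a $|S|\times|S|$ determinant. Each collision in $S$ forces a zero of this function. At one special point the function is a Vandermonde determinant, so it is not identically zero. Its degree then bounds the left side of~\eqref{eq:loss}.

The gain in degree comes from choosing a curve with an automorphism, so that each collision forces many zeros. The gain in noise comes from choosing maps that are linear over a large field. The constraints then form a space of constant dimension over that field, where a rank test tolerates constant noise.

\subsection{Related Work}

Turning a power of Frobenius into a low-degree substitution is due to Parvaresh and Vardy~\cite{PV05}. The base-$h$ monomials that we use are those of~\cite{GUV09}. Folding by an automorphism is due to Guruswami and Rudra~\cite{GR08}, and Guruswami~\cite{Gur10} first folded codes on cyclotomic (Carlitz) curves for list decoding.

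Counting the zeros of a determinant with multiplicity is the method of Bombieri and Pila~\cite{BP89} and Heath-Brown~\cite{HB02}. It also underlies the subspace designs of Guruswami and Kopparty~\cite{GK16}, and those of Guruswami, Xing and Yuan~\cite{GXY18}, who use cyclotomic curves. In those designs the determinant is indexed by a basis of a subspace. Ours is indexed by the elements of an arbitrary set, which may be exponentially large. The lower bound in part (c) is the familiar product-set obstruction for linear maps.

Our rank test is the distinguishing form of decoding with error-locating pairs~\cite{Pel92}, as used for binary Reed-Muller codes in~\cite{SSV17}. Its analysis borrows the symmetry argument of~\cite{KKMPSU17}. Hair and Sahai~\cite{HS26} also study expanding codes with polynomial stretch, for cryptographic use. We claim no priority for the mere existence of easy instances of polynomial size. The point of Main Theorem~\ref{thm:main2} is a deterministic construction with the stated expansion and noise.

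\section{Technical Overview}

\subsection{Collisions Are Zeros}

Suppose each left vertex $v$ carries $s$ functions $J_0(v),\dots,J_{s-1}(v)$ on a curve, and the seeds $i\in[k]$ are points of the curve. We ask for three properties.
\begin{itemize}
\item The functions have degree at most $\lambda$.
\item The values of the functions at the $i$-th seed are determined by $A_iv$.
\item At one special point, $J_j(v)=\alpha(v)^{h^j}$ for an injective map $\alpha$.
\end{itemize}
For $|S|\le h^s$, evaluate $|S|$ monomials in the $J_j$, of individual degree below $h$, at the elements of $S$. The determinant of this matrix is nonzero and has degree at most $|S|sh\lambda$. At the $i$-th seed it vanishes to order at least $|S|-|A_iS|$. So $k=sh\lambda/\eps$ seeds suffice. On the projective line, with $\lambda\le m$ and $s=t/\log h$, this recovers the bound of~\cite{GUV09}.

\subsection{Our Two Constructions}

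To save the factor $s$, we take $J_j(v)=f_v\circ\sigma^j$ for one function $f_v$ and an automorphism $\sigma$. The map $A_i$ records $f_v$ at $s+u-1$ consecutive points of a $\sigma$-orbit. One collision now forces a zero at $u$ different points, which divides the number of seeds by $u$.

For this to work, $\sigma$ must act as $z\mapsto z^h$ at a special point whose residue field has at least $2^m$ elements. For folded Reed-Solomon codes this forces $h$ to be nearly $m$, which cancels the saving. The Carlitz curve allows any $h$, even $h=2$, at the cost of a factor $\log_hm$ in the degree of $f_v$.

For Main Theorem~\ref{thm:main2} we return to the line and let $A_i$ consist of a constant number of trace maps to a large field $\F_q$. The conjugates of these traces supply the functions $J_j$.

\section{Preliminaries}

We use two published theorems.

\begin{theorem}[Weil bound for plane curves~\cite{AP96}]\label{thm:weil}
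An absolutely irreducible projective plane curve of degree $n$ over $\F_Q$, possibly singular, has at least $Q+1-(n-1)(n-2)\sqrt Q$ rational points.
\end{theorem}

\begin{theorem}[Friedgut-Kalai~\cite{FK96}]\label{thm:fk}
There is an absolute constant $c_1$ such that the following holds. Let $\mathcal E\subseteq\{0,1\}^n$ be an increasing event invariant under a transitive group of permutations, and let $\mu_p$ be the $p$-biased product measure. If $\mu_p(\mathcal E)>\gamma$ with $\gamma<1/2$, then $\mu_{p'}(\mathcal E)>1-\gamma$ whenever $p+c_1\log(1/2\gamma)/\log n\le p'\le1$.
\end{theorem}

Fix integers $h\ge2$ and $s\ge1$. For an integer $i\ge0$, let $i_0,i_1,\dots$ be its digits in base $h$. Given an ordered set $S$ with $|S|\le h^s$ and maps $J_0,\dots,J_{s-1}$ from $S$ to a commutative ring $R$, define
\begin{equation}\label{eq:det}
\Delta=\det\Bigl(\prod_{j<s}J_j(v)^{i_j}\Bigr)_{v\in S,\ 0\le i<|S|}.
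\end{equation}
A \emph{degree function} on a field is the negative of a non-Archimedean valuation. The usual degree on a rational function field extends to a degree function on its algebraic closure.

\begin{lemma}[Determinant Lemma]\label{lem:det}\mbox{}
\begin{enumerate}
\item If $R$ is a field and $J_j(v)=\alpha(v)^{h^j}$ for an injective map $\alpha$, then $\Delta\ne0$.
\item If $R$ is a field with a degree function, $\lambda\ge0$, and $\deg J_j(v)\le\lambda$ for all $j$ and $v$, then $\deg\Delta\le|S|sh\lambda$.
\item If $R=\F[[z]]$ and the tuples $(J_j(v))_{j<s}$ take at most $b$ distinct values modulo $z$, then $\Delta$ vanishes to order at least $|S|-b$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case the entries are $\alpha(v)^i$, so $\Delta$ is a Vandermonde determinant. In the second case every entry has degree at most $sh\lambda$. In the third case, group the rows by the value of the tuple modulo $z$, and subtract one row of each group from the other rows of that group. At least $|S|-b$ rows become divisible by $z$.
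\end{proof}

\section{Our Expanders}

\subsection{The Carlitz Curve}

Let $h$ be a power of two. Let $P=\sum_iP_iX^i\in\F_h[X]$ be primitive of degree $g$. This means that $P$ is monic and irreducible, and that $X$ has multiplicative order $n=h^g-1$ modulo $P$. In particular $P(0)\neq0$. Put
\[
\varphi_\tau(Z)=Z^h+\tau Z,\qquad \Psi(\tau,Z)=\frac1Z\sum_{i=0}^gP_i\,\varphi_\tau^i(Z),
\]
where $\varphi_\tau^i$ is the $i$-th iterate. The polynomial $\Psi\in\F_h[\tau,Z]$ is monic of degree $n$ in $Z$, has total degree $n$, and satisfies $\Psi(\tau,0)=P(\tau)$. The following facts are classical (see~\cite[Chapter 12]{Ros02}), and we include the short proof.

\begin{lemma}\label{lem:carlitz}
Let $\theta$ lie in an extension field of $\F_h$.
\begin{enumerate}
\item If $P(\theta)\ne0$, then $\Psi(\theta,Z)$ has $n$ distinct roots, and $\varphi_\theta$ permutes them in a single cycle.
\item Every root of $\Psi(0,Z)$ has degree $n$ over $\F_h$.
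\item If $P(\theta)=0$, then $\Psi(\theta,Z)=Z^n$. Moreover, $\Psi$ is absolutely irreducible.
\item Every root $\zeta$ of $\Psi(\tau,Z)$ in the algebraic closure of $\F_h(\tau)$ has $\deg\zeta\le1/(h-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the set of roots of $Z\Psi(\theta,Z)$ in an algebraic closure. The map $\varphi_\theta$ is $\F_h$-linear, and $V$ is the kernel of $P(\varphi_\theta)$. Hence $V$ is a vector space over the field $\F_h[X]/(P)$, which has $h^g$ elements, and $X$ acts on $V$ as $\varphi_\theta$. The derivative of $Z\Psi(\theta,Z)$ is the constant $P(\theta)$.

If $P(\theta)\ne0$, then $|V|=h^g$ and $V$ has dimension one. Since $P$ is primitive, part 1 follows. Part 2 is the case $\theta=0$, where $\varphi_0$ is the Frobenius map $Z\mapsto Z^h$.

If $P(\theta)=0$, then $|V|<h^g$, so $V=\{0\}$ and $\Psi(\theta,Z)=Z^n$. The constant term $P(\tau)$ of $\Psi$ has a simple zero at $\theta$. So Eisenstein's criterion at $\tau-\theta$ applies over $\overline{\F}_h[\tau]$, which proves part 3.

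Finally, suppose $\deg\zeta>1/(h-1)$. Then $\deg\varphi_\tau(\zeta)=h\deg\zeta>\deg\zeta$, so the degrees increase strictly along the orbit of $\zeta$. This contradicts part 1 with $\theta=\tau$.
\end{proof}

\subsection{Folded Coset Graphs}

\begin{theorem}\label{thm:folded}
Let $h\ge2$ be a power of two, $m\ge2$, and $0<\eps<1/2$. Let $g$ be the least integer with $h^g>m$, put $n=h^g-1$, and let $Q$ be the least power of $h$ with $Q\ge100n^4h/\eps$. For all integers $1\le s,u\le n$, there is an $(h^s,1-\eps)$-expanding $(m,k,d)$-coset graph with
\[
k=\Bigl\lceil\frac{ngsh}{u\eps}\Bigr\rceil,\qquad d=(s+u-1)\log Q .
\]
Its matrices can be computed in time $\poly(m,h,1/\eps)$.
\end{theorem}

\begin{proof}
Fix a primitive $P$ of degree $g$, and let $\Psi$ be as above.

\medskip\noindent\emph{Left vertices.} Since $n\ge m$, we may regard $\F_2^m$ as a subset of $\F_h^n$ by padding with zeros. For $v=(v_0,\dots,v_{n-1})$ put
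\[
f_v(\tau,Z)=\sum_{i<n}v_i\prod_{j<g}\varphi_\tau^j(Z)^{i_j}\ \in\ \F_h[\tau,Z].
\]
This polynomial depends linearly on $v$, and we need two of its properties. First, Lemma~\ref{lem:carlitz}(1) and (4) give
\begin{equation}\label{eq:height}
\deg f_v(\tau,\zeta)\le g\qquad\text{for every root $\zeta$ of $\Psi(\tau,Z)$,}
\end{equation}
because each term is a product of at most $g(h-1)$ roots. Second, $f_v(0,Z)=\sum_{i<n}v_iZ^i$. So for each root $z$ of $\Psi(0,Z)$, Lemma~\ref{lem:carlitz}(2) shows that
\begin{equation}\label{eq:special}
v\mapsto f_v(0,z)\text{ is injective},\qquad\text{and}\qquad f_v(0,\varphi_0^j(z))=f_v(0,z)^{h^j}.
\end{equation}

\medskip\noindent\emph{Seeds.} Call $(\theta,z)\in\F_Q^2$ a \emph{good point} if $\Psi(\theta,z)=0$ and $P(\theta)\ne0$. The curve $\Psi=0$ has at most $n$ points at infinity, and at most $g\le n$ affine points with $P(\theta)=0$. By Theorem~\ref{thm:weil} and Lemma~\ref{lem:carlitz}(3), the number of good points is at least $Q-n^2\sqrt Q-2n\ge Q/2$.

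By Lemma~\ref{lem:carlitz}(1), the map $(\theta,z)\mapsto(\theta,\varphi_\theta(z))$ splits the good points into cycles of length $n$. Each cycle contains $\lfloor n/u\rfloor\ge n/(2u)$ disjoint arcs of $u$ consecutive points. So there are at least $Q/(4u)$ disjoint arcs. This is at least $k$, since $4uk\le4n^3h/\eps+4n\le Q$.

Choose $k$ disjoint arcs, and let $(\theta_i,z_i)$ be the first point of the $i$-th arc. Define the $\F_2$-linear maps
\[
A_iv=\Bigl(f_v\bigl(\theta_i,\varphi_{\theta_i}^j(z_i)\bigr)\Bigr)_{0\le j<s+u-1}\ \in\ \F_Q^{\,s+u-1}.
\]
We have $n<hm$ and $Q=\poly(m,h,1/\eps)$. So $P$, the field $\F_Q$ and the good points can all be found by exhaustive search within the stated time.

\medskip\noindent\emph{Expansion.} Let $S\subseteq\F_2^m$ have size at most $h^s$. Let $\Delta(\tau,Z)\in\F_h[\tau,Z]$ be the determinant~\eqref{eq:det} for
\[
J_j(v)=f_v\bigl(\tau,\varphi_\tau^j(Z)\bigr),\qquad 0\le j<s,
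\]
and put
\[
\mathcal N(\tau)=\prod_{\zeta\,:\,\Psi(\tau,\zeta)=0}\Delta(\tau,\zeta).
\]
Since $\Psi$ is monic in $Z$, this product is the resultant of $\Psi$ and $\Delta$. It therefore lies in $\F_h[\tau]$, and forming it commutes with substituting for $\tau$.

By~\eqref{eq:special} and Lemma~\ref{lem:det}(1), every factor of $\mathcal N(0)$ is nonzero. Hence $\mathcal N\ne0$. The map $\varphi_\tau$ sends roots to roots, so~\eqref{eq:height} and Lemma~\ref{lem:det}(2) give
\begin{equation}\label{eq:degN}
\deg\mathcal N\le n\cdot|S|shg .
\end{equation}

Now let $\theta$ be the first coordinate of a good point. The $n$ roots of $\Psi(\theta,Z)$ are simple and lie in $\F_Q$. By Hensel's lemma, each root $z$ lifts to a root $\zeta_z\in\F_Q[[\tau-\theta]]$ of $\Psi(\tau,Z)$, and
\[
\mathcal N=\prod_z\Delta(\tau,\zeta_z).
\]
Suppose $(\theta,z)$ lies on the $i$-th arc. Then $\theta=\theta_i$, and $z=\varphi_\theta^l(z_i)$ for some $0\le l<u$. Modulo $\tau-\theta$, the tuple $\bigl(f_v(\tau,\varphi_\tau^j(\zeta_z))\bigr)_{j<s}$ consists of the entries $l,\dots,l+s-1$ of $A_iv$. So it takes at most $|A_iS|$ values as $v$ ranges over $S$. By Lemma~\ref{lem:det}(3), the factor $\Delta(\tau,\zeta_z)$ vanishes at $\theta$ to order at least $|S|-|A_iS|$.

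The arcs are disjoint and have $u$ points each. Adding up these orders of vanishing and using~\eqref{eq:degN}, we get
\[
u\sum_{i=1}^k\bigl(|S|-|A_iS|\bigr)\le\deg\mathcal N\le ngsh\,|S|\le u\eps k|S| .
\]
This is~\eqref{eq:loss}.
\end{proof}

\subsection{Coset Graphs over a Large Field}

\begin{theorem}\label{thm:large}
Let $\ell>c\ge2$ and $a,s\ge1$ be integers with $\gcd(s,c-1)=1$. Put $Q=2^{ac}$ and $q=Q^s$. There are $Q$ explicit $\F_q$-linear maps $\F_q^\ell\to\F_q^c$ whose coset graph is $(q^{c-1},1-\eps)$-expanding, where $\eps=c\ell s^2/2^a$.
\end{theorem}

\begin{proof}
Put $h=2^{a(c-1)}$, so that $h^c=Q^{c-1}$ and $h^{cs}=q^{c-1}$. Identify $\F_q^\ell$ with the field $K=\F_{q^\ell}$, which has degree $s\ell$ over $\F_Q$. Let $\beta$ generate $K$ over $\F_2$. For $0\le j<cs$ and $0\le l<\ell$, define the automorphism
\[
\sigma_{j,l}(v)=v^{h^jq^l}.
\]

Fix $0\le b<c$, and consider the indices $j=b+cj'$ with $0\le j'<s$. For these indices,
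\begin{equation}\label{eq:coset}
\sigma_{j,l}(v)=\bigl(v^{h^b}\bigr)^{Q^{(c-1)j'+sl}} .
\end{equation}
Since $\gcd(s,c-1)=1$, the $s\ell$ integers $(c-1)j'+sl$ are distinct modulo $s\ell$. So these automorphisms are distinct, and so are the points $\sigma_{j,l}^{-1}(\beta)$. By interpolation, there is $w_b\in K[\tau]$ of degree below $s\ell$ such that, for all these $j$ and $l$,
\[
w_b\bigl(\sigma_{j,l}^{-1}(\beta)\bigr)=\begin{cases}1&\text{if }l=0,\\0&\text{if }l\ne0.\end{cases}
\]
For $\theta\in\F_Q$, let $\theta_b\in\F_Q$ be the unique element with $\theta_b^{h^b}=\theta$. Define the $\F_q$-linear map
\[
A_\theta v=\Bigl(\Tr_{K/\F_q}\bigl(w_b(\theta_b)\,v\bigr)\Bigr)_{0\le b<c}\ \in\ \F_q^c .
\]
The field $K$ and the element $\beta$ can be constructed deterministically in time $\poly(\log|K|)$~\cite{Sho90}. The remaining steps are linear algebra, so the maps are explicit.

Write $w^\sigma$ for the polynomial obtained by applying $\sigma$ to the coefficients of $w$. Then $w^\sigma(z)=\sigma(w(\sigma^{-1}(z)))$. For $0\le j<cs$ and $b=j\bmod c$, put
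\[
J_j(v)=\sum_{l<\ell}w_b^{\sigma_{j,l}}(\tau)\,\sigma_{j,l}(v)\ \in\ K[\tau].
\]
This polynomial has degree below $s\ell$. At $\tau=\beta$ it equals $v^{h^j}$, by the choice of $w_b$. For $\theta\in\F_Q$, equation~\eqref{eq:coset} gives $\sigma_{j,l}(\theta_b)=\theta$. So at $\tau=\theta$ it equals
\[
\sum_{l<\ell}\sigma_{j,l}\bigl(w_b(\theta_b)\,v\bigr)=\Bigl(\Tr_{K/\F_q}\bigl(w_b(\theta_b)\,v\bigr)\Bigr)^{h^j},
\]
which is determined by $A_\theta v$.

Let $|S|\le h^{cs}$, and let $\Delta\in K[\tau]$ be the determinant~\eqref{eq:det} formed from these $cs$ functions. By Lemma~\ref{lem:det}, $\Delta(\beta)\ne0$, the degree of $\Delta$ is at most $|S|\cdot cs\cdot h\cdot s\ell$, and $\Delta$ vanishes at each $\theta\in\F_Q$ to order at least $|S|-|A_\theta S|$. Therefore
\[
\sum_{\theta\in\F_Q}\bigl(|S|-|A_\theta S|\bigr)\le c\ell s^2h\,|S|=\eps Q|S| .\qedhere
\]
\end{proof}

\subsection{A Lower Bound on the Degree}

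\begin{lemma}\label{lem:lower}
Let $1\le d\le m/2$, $t\ge1$ and $\eps<1/2$. Every $(2^t,1-\eps)$-expanding $(m,k,d)$-coset graph has $k\ge mt/(4\eps d)$.
\end{lemma}

\begin{proof}
Put $b=\lfloor(m-1)/d\rfloor$, so that $b\ge m/d-1\ge m/(2d)$. Any $b$ of the maps have a common nonzero kernel vector. Split the first $\min(k,bt)$ maps into at most $t$ groups of size at most $b$, and choose such a vector for each group. Let $S$ be the span of the chosen vectors.

Then $|S|\le2^t$, and $|A_iS|\le|S|/2$ for each of these maps. By~\eqref{eq:loss}, $\min(k,bt)\le2\eps k$. Since $2\eps<1$, the minimum is $bt$, and so $k\ge bt/(2\eps)$.
\end{proof}

\section{Distinguisher for Coset Graphs over a Large Field}

Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. For integers $\ell>c\ge1$, define
\[
\rho(\ell,c)=\Pr\bigl[U_1+\dots+U_\ell\le(\ell-c)/2\bigr]\ \in\ (0,1/2).
\]
For fixed $c$, the central limit theorem gives $\rho(\ell,c)\to1/2$ as $\ell\to\infty$.

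\begin{theorem}\label{thm:test}
Fix $\ell>c\ge1$, write $\rho=\rho(\ell,c)$, and fix $\eta<\max\{\rho/2,\ 2\rho-1/2\}$. Let $q\to\infty$ through powers of two, and let $H$ be any coset graph given by $\F_q$-linear maps $\F_q^\ell\to\F_q^c$. The $\eta$-noisy XOR problem on $H$ is solvable in time $\poly(M)$ with advantage $1-o(1)$, where $M=q^\ell$.
\end{theorem}

\begin{proof}
Let $r=\lfloor((\ell-c)(q-1)-1)/2\rfloor$. Consider the monomials in $\ell$ variables with individual degrees below $q$ and total degree at most $r$. Their number $D$ satisfies $D/M\to\rho$. Let $G_v\in\F_q^D$ list their values at the point $v\in\F_q^\ell$. These monomials are linearly independent as functions, so the vectors $G_v$ span $\F_q^D$. For $y\in\F_2^M\subseteq\F_q^M$, put
\[
W(y)=\sum_{v\in\F_q^\ell}y_v\,G_vG_v^{\mathsf T}.
\]
Fix a constant $\eta'$ with $\eta<\eta'<\max\{\rho/2,\ 2\rho-1/2\}$. The algorithm answers ``planted'' exactly when $\rank W(y)\le\eta'M$.

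\medskip\noindent\emph{The planted case.} A column of $A_H$ is the indicator of a set $\{v:A_iv=z\}$. It equals
\[
\prod_{b<c}\Bigl(1-\bigl((A_iv)_b-z_b\bigr)^{q-1}\Bigr),
\]
a polynomial in $v$ of degree at most $c(q-1)$. Every polynomial of degree below $\ell(q-1)$ sums to zero over $\F_q^\ell$, and $2r+c(q-1)<\ell(q-1)$. So $W$ vanishes on every column of $A_H$. Since $W$ is additive, $W(A_Hx+e)=W(e)$. This matrix has rank at most $\wt(e)$, which is at most $\eta'M$ with probability $1-o(1)$.

\medskip\noindent\emph{The null case, first bound.} Choose a set $I$ of $D$ points whose vectors $G_v$ form a basis, and condition on the entries of $y$ outside $I$. In this basis $W(y)=W_0+\mathrm{diag}(y_I)$ for a fixed matrix $W_0$.

Reveal the entries of $y_I$ one at a time, and follow the ranks of the leading principal submatrices. When a matrix is bordered by one row and one column, at most one value of the new corner entry leaves its rank unchanged. So each step raises the rank with conditional probability at least $1/2$. Hence $\rank W(y)\ge(\rho/2-o(1))M$ with probability $1-o(1)$.

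\medskip\noindent\emph{The null case, second bound.} Let $B_p$ contain each point independently with probability $p$. Let $\pi(p)$ be the probability that $G_0$ lies in the span of $\{G_v:v\in B_p\setminus\{0\}\}$. Invertible affine maps preserve the space of functions of degree at most $r$, and hence the linear dependencies among the $G_v$. So we get the same probability with any other point in place of $0$.

At most $D$ of the vectors indexed by $B_p$ lie outside the span of the others. Taking expectations gives $pM(1-\pi(p))\le D$. Thus $\pi(p_0)$ is bounded away from zero at $p_0=(\rho+1/2)/2<1/2$. The event defining $\pi$ is increasing, and it is invariant under $\mathrm{GL}_\ell(\F_q)$, which acts transitively on the nonzero points. Theorem~\ref{thm:fk} now gives $\pi(1/2)=1-o(1)$.

The support $B$ of a uniform $y$ is distributed as $B_{1/2}$. Let $G_B$ be the matrix with columns $G_v$ for $v\in B$. The deficiency $D-\rank G_B$ is at most the number of vectors $G_v$ outside the column span of $G_B$. The expectation of this number is at most $M(1-\pi(1/2))=o(M)$. So with probability $1-o(1)$ we have $\rank G_B=D-o(M)$ and $|B|\le(1/2+o(1))M$. Sylvester's rank inequality then gives
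\[
\rank W(y)=\rank\bigl(G_BG_B^{\mathsf T}\bigr)\ge2\rank G_B-|B|\ge\bigl(2\rho-\tfrac12-o(1)\bigr)M .
\]

One of the two bounds exceeds $\eta'M$, so the algorithm answers ``null'' with probability $1-o(1)$.
\end{proof}

\begin{remark}
The planted case used only the bound $\wt(e)\le\eta'M$. The test therefore also succeeds when the errors are chosen by an adversary who knows $x$.
\end{remark}

\section{Putting Everything Together}

\begin{proof}[Proof of Main Theorem~\ref{thm:main1}]
Part (c) is Lemma~\ref{lem:lower}. For the other two parts we apply Theorem~\ref{thm:folded}, in which $m\le n<hm$ and $g\le1+\log m/\log h$.

For part (a), take $h=2$ and $s=t$. Then $\log Q=O(L)$ and $g=O(L)$. Put $u=\lfloor d/(2\log Q)\rfloor$. If $C$ is large enough, then $t\le u\le m\le n$. The output has at most $2u\log Q\le d$ bits, and we pad it with zeros to length $d$. The degree is
\[
k=\Bigl\lceil\frac{2ngt}{u\eps}\Bigr\rceil=O\Bigl(L^2\cdot\frac{mt}{\eps d}\Bigr).
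\]

For part (b), take $h=2^{\lceil\delta L/2\rceil}$ and $s=u=\lceil t/\log h\rceil$. Then $h^s\ge2^t$, $h^2\le4(m/\eps)^\delta$, $g\le3/\delta$ and $\log Q=O(L)$. Hence
\[
k=\Bigl\lceil\frac{ngh}{\eps}\Bigr\rceil=O\Bigl(\frac1\delta\Bigl(\frac m\eps\Bigr)^{1+\delta}\Bigr),\qquad d\le2s\log Q=O\Bigl(\frac t\delta+L\Bigr).
\]

In both parts the running time is $\poly(m/\eps)$, which is $\poly(m,k)$.
\end{proof}

\subsection{The Easy Instances}

\begin{proof}[Proof of Main Theorem~\ref{thm:main2}]
Put $c=\lfloor1/\alpha\rfloor+1$, and choose a constant $\ell>c$ with $2\rho(\ell,c)-1/2>\eta$. Let $s\to\infty$ through the integers coprime to $c-1$, and put $a=\lceil3\log s\rceil$. Theorem~\ref{thm:large} gives explicit coset graphs with
\[
k=Q=\Theta(s^{3c}),\qquad N=Qq^c,\qquad M=q^\ell,\qquad q=Q^s .
\]
They are $(q^{c-1},1-O(1/s))$-expanding.

We have $N=q^{c+o(1)}$ and $1/c<\alpha$. So $q^{c-1}\ge N^{1-\alpha}$ for large $s$. Also $N<M\le N^{\ell/c}$ for large $s$, and $k=(\log N)^{O(1/\alpha)}$ because $\log N\ge s$. Theorem~\ref{thm:test} supplies the algorithm.

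For the last claim, take $\ell=c+1$ and $\eta=\rho(c+1,c)/4$. Then $M\le N^{1+1/c}\le N^{1+\alpha}$, and Theorem~\ref{thm:test} applies again.
\end{proof}

\end{document}
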